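# Polymer pinning dynamics: sharp spectral gap, free boundary limit, and cutoff in all phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat-bath dynamics of a polymer of length $L$ above a wall, with pinning strength $\lambda$. Throughout the localized phase $\lambda>2$ we prove three results. The spectral gap is asymptotic to $\arcsin^2(1-2/\lambda)/(2L)$. Cutoff occurs at an explicit multiple of $L^2$. A macroscopic droplet follows a free boundary problem with contact slope $1-2/\lambda$. These results settle conjectures of Caputo, Martinelli and Toninelli and of Lacoin. We also prove worst-case cutoff at time $\pi^{-2}L^2\log L$ for $1<\lambda\le2$, as conjectured by Yang. Cutoff therefore holds for every $\lambda>0$.

## 1. Introduction

For even $L$, let $\Omega_L$ be the set of paths $\eta=(\eta_0,\dots,\eta_L)$ with $\eta_0=\eta_L=0$, heights $\eta_x\ge0$, and steps $s_x=\eta_x-\eta_{x-1}=\pm1$. Let $N(\eta)$ be the number of zeros in $(0,L)$, and set
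$$\mu(\eta)=\lambda^{N(\eta)}/Z_L .$$

The dynamics resamples each height at rate one from its conditional law. Thus a corner at $x$ flips, $\eta\to\eta^x$, at rate $R_x(\eta)=1/2$, with three exceptions. Creating a zero has rate $\lambda/(1+\lambda)$, removing a zero has rate $1/(1+\lambda)$, and flips below the wall are forbidden. If no flip is possible at $x$, we put $\eta^x=\eta$ and $R_x=0$.

We write $\mathcal L$ for the generator, $\mathrm{gap}_L$ for its spectral gap, and $T_{\rm mix}(\varepsilon)$ for the worst-case total variation mixing time. The polymer is delocalized for $\lambda<2$, critical at $\lambda=2$, and localized for $\lambda>2$.

### Previous results

* Caputo, Martinelli and Toninelli [CMT] proved that for every $\lambda>0$,
$$\mathrm{gap}_L\ge\kappa_L:=1-\cos(\pi/L),\qquad T_{\rm mix}(1/4)=O(L^2\log L).\tag{1}$$
For $\lambda>2$ they proved $\mathrm{gap}_L=O(1/L)$ and $T_{\rm mix}\ge cL^2$, and conjectured that these are the true orders. They also announced a gap of order $1/L$ when $\lambda\gtrsim L^4$. At $\lambda=2$ their lower bound on $T_{\rm mix}$ is of order $L^2$.
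* Lacoin [La] treated $\lambda=\infty$, where contacts are never lost. He obtained a Stefan problem as the scaling limit, and $T_{\rm mix}\sim L^2/4$. For $2<\lambda<\infty$ he conjectured a free boundary limit with contact slope $1-2/\lambda$ [La, §2.7].
* Yang [Y] proved cutoff at $\pi^{-2}L^2\log L$ for $\lambda\le1$. For $1<\lambda<2$ he proved it for the larger of the mixing times from the two extremal paths. He conjectured the worst-case statement for $1<\lambda\le2$, and suggested $T_{\rm mix}\sim C(\lambda)L^2$ for $\lambda>2$.

To my knowledge these are the best previous results.

### New results

For $\lambda>2$ put $d=1-2/\lambda$ and $\theta=\arcsin d$.

**Theorem 1 (spectral gap).** For every $\lambda>2$,
$$\lim_{L\to\infty}L\cdot\mathrm{gap}_L=\tfrac12\arcsin^2(1-2/\lambda).$$

**Theorem 2 (cutoff).** Fix $\varepsilon\in(0,1)$.

(a) If $\lambda>2$, then $T_{\rm mix}(\varepsilon)/L^2\to T_*$, where
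$$T_*=\min_{t\ge0}\Big(t+\frac{A(t)}d\Big),\qquad A(t)=\frac8{\pi^3}\sum_{j\ge0}\frac{(-1)^j}{(2j+1)^3}e^{-(2j+1)^2\pi^2t/2}.$$

(b) If $0<\lambda\le2$, then $T_{\rm mix}(\varepsilon)\sim\pi^{-2}L^2\log L$.

Let $\mathcal K$ be the compact space of nonnegative 1-Lipschitz functions on $[0,1]$ that vanish at $0$ and $1$, with the uniform norm. Define $h_\eta\in\mathcal K$ by $h_\eta(x/L)=\eta_x/L$ and linear interpolation.

Call $h\in\mathcal K$ a *droplet* if either $h=0$, or $\{h>0\}$ is an interval $(\alpha,\beta)$, $h\in H^2(\alpha,\beta)$, and
$$h'(\alpha+)\ge d\ \text{ with equality if }\alpha>0,\qquad h'(\beta-)\le-d\ \text{ with equality if }\beta<1 .$$

A *solution of the free boundary problem* is a continuous map $t\mapsto u(t)\in\mathcal K$ such that:

1. $\partial_tu\in L^2$ on bounded time intervals;
2. $\partial_tu=\frac12\partial_x^2u$ on $\{u>0,\ t>0\}$;
3. $u(t)$ is a droplet for almost every $t$.

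At a smooth interior contact point these conditions give $\alpha'=-\partial_x^2u/(2d)$. This is Lacoin's equation in our normalization, and it is also the one-dimensional flame propagation problem of [CV]. The inequalities at $0$ and $1$ appear because the contact points cannot leave $[0,1]$.

**Theorem 3 (scaling limit).** Let $\lambda>2$, and let $u_0\in\mathcal K$ be such that $\{u_0>0\}$ is an interval. There is a unique solution $u$ on $[0,\infty)$ with $u(0)=u_0$. If $h_{\eta(0)}\to u_0$, then for every $T$,
$$\sup_{t\le T}\|h_{\eta(L^2t)}-u(t)\|_\infty\to0\quad\text{in probability.}$$

### Method

The usual approach to local equilibrium meets an obstacle here: a box with elevated boundary heights can have an exponentially small gap [LT]. We instead write the polymer as the reflection of a sequence of independent spins. A spin can be carried to the wall by corner flips, and there its value is irrelevant. The wall thus acts as a reservoir of density $1/\lambda$, which fixes the contact slope (Section 2).

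This yields a description of all measures whose Dirichlet form is $O(1/L)$ (Section 3). The three results for $\lambda>2$ follow from it (Sections 4 and 5). Section 6 treats $\lambda\le2$ by a separate entropy argument.

Several ideas are borrowed. Entropy production and one-block estimates come from hydrodynamic limit theory [KL]; see also [FS]. We also use the time reversal argument of Lyons and Zheng, Wilson's coupling [W], the martingale method of Lu–Yau and Lee–Yau, and a two-scale decomposition in the spirit of Grunewald, Otto, Villani and Westdickenberg.

### Notation and standard facts

Constants may depend on $\lambda$, and $L$ is large. The highest path is denoted $\wedge$. Put
$$\mathcal E_x(g)=\tfrac12\mu\big[R_x\,(g(\eta^x)-g(\eta))^2\big],\qquad \mathcal E_W=\sum_{x\in W\cap(0,L)}\mathcal E_x,\qquad \mathcal E=\mathcal E_{(0,L)}.$$
Away from the wall, $\mathcal L\eta_x=\Delta\eta_x:=\frac12(\eta_{x-1}+\eta_{x+1})-\eta_x$.

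The update at $x$ is stochastically increasing in the neighbouring heights. Common clocks and coins therefore give an order-preserving coupling. This also applies to dynamics on subintervals with ordered boundary heights of the same parity.

We have $\min\mu\ge e^{-C_0L}$. Let $f_t$ be the density of $\eta(t)$ with respect to $\mu$, and let $H(t)=\mu(f_t\log f_t)$. Then
$$H'(t)\le-4\mathcal E(\sqrt{f_t}),\qquad H(0)\le C_0L,\qquad\int_0^\infty\mathcal E(\sqrt{f_t})\,dt\le C_0L.\tag{2}$$

## 2. The wall as a reservoir

In Sections 2–5 we assume $\lambda>2$. Let $p=1/\lambda$ and $q=1-p$. Under $\mathbf P$, let $\omega_1,\dots,\omega_L$ be independent $\pm1$ spins with $\mathbf P(\omega_x=1)=p$. Their mean is $-d$. Write $S_I=\sum_{x\in I}\omega_x$, and define a path by
$$\eta_0=0,\qquad \eta_x=|\eta_{x-1}+\omega_x|.$$
Call step $x$ *forced* if $\eta_{x-1}=0$ and $\omega_x=-1$. Then
$$s_x=\omega_x+2\cdot\mathbf 1\{x\text{ is forced}\}.\tag{3}$$

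Let $\Sigma=\{\omega:\eta_L=0\}$. A path in $\Omega_L$ has $\mathbf P$-probability $p^{L/2-N-1}q^{L/2}$, which is proportional to $\lambda^N$. So $\eta$ has law $\mu$ under $\mathbf P(\cdot\mid\Sigma)$. We denote this conditional measure by $\mu$ as well. Functions $g$ on $\Omega_L$ are regarded as functions on $\Sigma$.

Suppose $\omega^-$ and $\omega^+$ differ only at $x$, where $\omega_x^\pm=\pm1$. Let $y\ge x$ be the first forced step of $\omega^-$ at or after $x$, with $y=\infty$ if there is none. The recursion gives
$$\eta^+=\eta^-+2\cdot\mathbf 1_{[x,y)}.\tag{4}$$
The forced steps of $\omega^+$ are those of $\omega^-$ other than $y$. If $\eta^+$ vanishes at some $b\ge x$, then $y\le b$.

**Lemma 4.** Fix $1\le x\le b\le L$. Summing over the above pairs in $\Sigma$ for which $y\le b$,
$$\sum\big(\mu(\omega^-)+\mu(\omega^+)\big)\big(g(\omega^+)-g(\omega^-)\big)^2\le C(b-x)\,\mathcal E_{[x,b]}(g).$$

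*Proof.* Pairs with $y=x$ contribute zero, so assume $y>x$. For $x\le j\le y$, obtain $\sigma_j^\pm$ from $\omega^\pm$ by removing spin $x$ and reinserting it at position $j$. The height of $\sigma_j^\pm$ at $j-1$ equals $\eta_j^-+1\ge1$ if $j<y$, and equals $0$ if $j=y$.

Exchanging spins $j$ and $j+1$ when the height at $j-1$ is positive either does nothing or flips the corner at $j$. So all the $\sigma_j^\pm$ lie in $\Sigma$, and consecutive ones differ by at most that flip. Moreover $\sigma_y^+$ and $\sigma_y^-$ give the same path, because their differing spin is read at height zero. By Cauchy–Schwarz,
$$\big(g(\omega^+)-g(\omega^-)\big)^2\le2(b-x)\sum_\pm\sum_{j=x}^{y-1}\big(g(\sigma^\pm_{j+1})-g(\sigma^\pm_j)\big)^2 .$$

For fixed $j$ and sign, the map $\omega^\pm\mapsto\sigma_j^\pm$ is a fixed permutation of coordinates. It is therefore injective and preserves weights. Also $\mu(\omega^+)=(p/q)\mu(\omega^-)$, and the nonzero rates are bounded below. So the weighted sum of the $j$-th terms is at most $C\mathcal E_j(g)$. ∎

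In the next two lemmas $\mu(g^2)=1$ and $\nu=g^2\mu$. The function $g$ may change sign.

**Lemma 5.** Let $I=(a,a+n]\subset[1,L]$, $r\ge n$ and $\delta>0$. Each of the following events has $\nu$-probability at most $C_\delta\big(e^{-c_\delta n}+r\,\mathcal E_{(a,a+r]}(g)\big)$.

(A) The path has a zero in $[a+n,a+r]$, and $S_I\ge(-d+\delta)n$.

(B) There are at least $n$ forced steps in $(a+n,a+r]$, and $S_I\le(-d-\delta)n$.

*Proof.* (A) Let $E_k\subset\Sigma$ be the event that there is such a zero and that $I$ contains exactly $k$ plus spins. Put $m_k=\nu(E_k)$. By (4), lowering one of these $k$ spins gives an element of $E_{k-1}$, and $y\le a+r$. Each element of $E_{k-1}$ arises in at most $n-k+1$ ways.

Apply the triangle inequality in $\ell^2$ over these pairs, with weights $\mu(\omega^+)$. It gives
$$\sqrt{k\,m_k}\le\sqrt{\tfrac pq(n-k+1)\,m_{k-1}}+\sqrt{D_k},$$
where $D_k$ is the sum of $\mu(\omega^+)(g(\omega^+)-g(\omega^-))^2$ over the pairs. By Lemma 4, $\sum_kD_k\le Cnr\,\mathcal E_{(a,a+r]}(g)$.

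For $k>k_0=\lceil(p+\delta/4)n\rceil$ we have $\frac pq\cdot\frac{n-k+1}k\le\frac p{p+\delta/4}<1$. Hence, for some $\gamma=\gamma(\delta)<1$,
$$m_k\le\gamma\,m_{k-1}+C_\delta D_k/n .$$
Iterating from $m_{k_0}\le1$ and summing over $k\ge(p+\delta/2)n$ proves the bound.

(B) Now let $E_k$ be the event that $I$ contains exactly $k$ minus spins and $(a+n,a+r]$ contains at least $k$ forced steps. Raising one of these $k$ spins has $y\le a+r$ and removes only one forced step. It therefore gives an element of $E_{k-1}\subset\Sigma$. Repeat the argument with $p$ and $q$ exchanged. Event (B) is contained in the union of the $E_k$ with $k\ge(q+\delta/2)n$. ∎

An *excursion* is the part of a path between consecutive zeros. Put $\ell=2\lceil\log^2L\rceil$ and
$$G=\{\text{every excursion has length at most }\ell\}.$$

**Lemma 6.** For $M\le L$, the $\nu$-probability that some excursion has length in $(\ell,M]$ is at most $CM\mathcal E(g)+o(1)$.

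*Proof.* Let $k=\lceil2+4/d\rceil$. Consider an excursion with length in $[kn,2kn]$. Only its first step can be forced. Take the blocks $I=(in,(i+1)n]$ contained in its remaining steps. They cover all but at most $2n$ steps of the excursion. So there are at least $k-2$ of them, and $\sum_IS_I\ge-2n$. One of them therefore has $S_I\ge-dn/2$.

Apply (A) with $r=2kn$ and sum over blocks. The windows $(a,a+r]$ have bounded overlap, so such an excursion exists with probability at most $C(Le^{-cn}+n\mathcal E(g))$. Now sum over the powers of two $n\in[\ell/(2k),M/k]$. ∎

The next lemma is a Poincaré inequality on a monotone subset of the cube. For general results of this type for the uniform measure, see [Ch] and the work of Ding–Mossel and Fei–Ferreira Pinto cited there. Our case has a direct proof.

**Lemma 7.** We have $\mu(G)\to1$, and for every $g$,
$$\mu\big[(g-\mu(g\mid G))^2\,\mathbf 1_G\big]\le C(\log L)^5\,\mathcal E(g).$$

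*Proof.* As a subset of $\{\pm1\}^L$, the set $G$ is the intersection of the following decreasing events $B_I$:

* for each interval $I=(a,L]$, the event $S_I\le0$;
* for each $I=(a,a+\ell]\subset[1,L]$ with $a$ odd, the event that $S_{(a,z]}<0$ for some $z\in I$.

The first family defines $\Sigma$. Indeed $\eta_L\ge S_{(a,L]}$ for all $a$, and if $\eta_L\ge2$, the spin sum after the first step following the last zero is positive. The second family excludes long excursions. Indeed, heights at odd times are positive, so a violation makes $\eta$ positive on $[a,a+\ell]$. Conversely, a long excursion starting at $a-1$ gives a violation.

Hoeffding's inequality gives $\mathbf P(B_I^c)\le e^{-d^2|I|/2}$. Hence, with the product over both families,
$$\prod\mathbf P(B_I)^{|I|}\ge c>0.\tag{5}$$
By Harris' inequality $\mathbf P(\Sigma)\ge c$, and so $\mu(G^c)\le CLe^{-d^2\ell/2}\to0$.

Consider an auxiliary chain on $G$. At rate one each site proposes a fresh $\mathbf P$-spin, which is accepted if the result lies in $G$. This chain is reversible for $\mu(\cdot\mid G)$. Let $T=2\log L$. With probability tending to one, every site rings in both $[0,T]$ and $(T,2T]$. Condition on such ring times.

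Let $\zeta_x(t)$ be the last value proposed at $x$ by time $t$. Minus proposals are always accepted, so the chain lies below $\zeta(t)$ for $t\ge T$. Let $\tau_x$ be the last ring at $x$ before $2T$. If $\zeta(\tau_x)\in B_I$ for all constraints with $I\ni x$, then this last proposal is accepted, whatever the initial state.

These events are decreasing in the independent proposals, and each $\zeta(\tau_x)$ has law $\mathbf P$. By Harris' inequality and (5), they all hold with probability at least $c$. In that case all initial states have coalesced by time $2T$. The auxiliary chain therefore has gap at least $c'/\log L$.

Every transition of this chain at $x$ has $y\le x+\ell$, by (4). Lemma 4 thus bounds its Dirichlet form by $C\ell^2\mathcal E(g)$. ∎

## 3. Measures with Dirichlet form of order $1/L$

**Proposition 8.** Along a sequence of values of $L$, let $g=g_L$ satisfy $\mu(g^2)=1$ and $L\mathcal E(g)\le B$. Suppose that the law of $h_\eta$ under $\nu=g^2\mu$ converges to $\Lambda$. Then:

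(a) $\Lambda$-almost surely, if $\{h>0\}$ is an interval, then $h$ is a droplet;

(b) $\limsup\nu(G^c)\le\Lambda(h\ne0)$;

(c) $B\ge\frac12\theta^2\,\Lambda(h\ne0)$.

We pass to subsequences freely in the proof.

### Step 1: the energy away from the wall

Define
$$\mathcal I(h)=\sup_{\phi\in C_c^\infty(\{h>0\})}\Big\{\frac14\int\phi'h'-\frac18\int\phi^2(1-h'^2)\Big\}.$$
We claim that
$$\int\mathcal I\,d\Lambda\le B.\tag{6}$$

Define a measure on $\mathcal K$ by
$$\Gamma_L(\chi)=\frac L2\sum_x\mu\big[R_x\,(g(\eta^x)-g(\eta))^2\chi(h_\eta)\big].$$
Its mass is at most $B$, so we may assume $\Gamma_L\to\Gamma$.

Fix $\phi\in C_c^\infty(0,1)$ and write $\phi_x=\phi(x/L)$. Let $U_\phi$ be the open set of $h\in\mathcal K$ that are positive on $\operatorname{supp}\phi$. Let $\chi\ge0$ have compact support in $U_\phi$ and be Lipschitz for the $L^1$ distance, which induces the topology of $\mathcal K$. One flip changes $\chi(h_\eta)$ by $O(L^{-2})$. Where $\chi>0$, the heights near $L\operatorname{supp}\phi$ are of order $L$. Flips there have rate $1/2$ and preserve $\mu$.

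For such a flip at $x$, let $g_-$ and $g_+$ be the values of $g$ at the lower and upper path. Use
$$(g_+-g_-)^2\ge a(g_+^2-g_-^2)-\tfrac{a^2}2(g_+^2+g_-^2)\qquad\text{with }a=\phi_x/L.$$
The indicators of a peak and of a valley at $x$ have difference $(s_x-s_{x+1})/2$ and sum $(1-s_xs_{x+1})/2$. Summation by parts gives
$$\Gamma_L(\chi)\ge\nu\Big[\chi\cdot\Big(\frac14\int\phi'h_\eta'-\frac1{8L}\sum_x\phi_x^2(1-s_xs_{x+1})\Big)\Big]-O(1/L).\tag{7}$$

By Cauchy–Schwarz, $\mu|g^2(\eta^z)-g^2(\eta)|\le C\sqrt{\mathcal E(g)}\to0$, uniformly in $z$. Away from the wall, a flip exchanges two adjacent steps. So for fixed $k$ and $\phi_x\neq0$, the steps $s_x,\dots,s_{x+k-1}$ are exchangeable under $\chi\nu$, up to an error $o(1)$ in total variation. If $\bar s_x$ is their average, then
$$\nu[\chi\,s_xs_{x+1}]=\nu[\chi\,\bar s_x^2]+O(1/k)+o(1).$$
For smooth $\psi$ we have $\bar s_x^2\ge2\psi(x/L)\bar s_x-\psi(x/L)^2$. Insert this in (7), and let $L\to\infty$ and then $k\to\infty$. We get $\Gamma(\chi)\ge\Lambda(\chi\mathcal J_{\phi,\psi})$, where
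$$\mathcal J_{\phi,\psi}(h)=\frac14\int\phi'h'-\frac18\int\phi^2(1-2\psi h'+\psi^2)$$
is continuous on $\mathcal K$.

Since $\chi$ is arbitrary, the density of the $\Lambda$-absolutely continuous part of $\Gamma$ is at least $\mathcal J_{\phi,\psi}$ almost surely on $U_\phi$. Taking the supremum over countable dense families of $\phi$ and $\psi$ shows that this density is at least $\mathcal I$. This proves (6).

If $\mathcal I(h)<\infty$, scaling $\phi$ gives $(\int\phi'h')^2\le8\mathcal I(h)\int\phi^2(1-h'^2)$. By the Riesz representation theorem, there is $F$ such that
$$h''=F\sqrt{1-h'^2}\ \text{ on }\{h>0\},\qquad\int_{\{h>0\}}F^2\le8\,\mathcal I(h).\tag{8}$$
In particular, $h$ is $H^2$ on each component of $\{h>0\}$.

### Step 2: the slope at the wall

Let $\mathcal Z_\eta=\{x/L:\eta_x=0\}$, and let $w_\omega$ interpolate $x/L\mapsto S_{(0,x]}/L$. Give closed sets the Hausdorff topology. We may assume that $(h_\eta,w_\omega,\mathcal Z_\eta)$ converges in law under $\nu$ to $(h,w,\mathcal Z)$. Then $w$ is 1-Lipschitz and $h=0$ on $\mathcal Z$. By (3), $h-w$ is constant on each component of $[0,1]\setminus\mathcal Z$. We call these components *holes*.

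Fix a rational $\delta\in(0,d)$ and an integer $k\ge1$. For $1\le i\le m$, put $w_i=w(\frac im)-w(\frac{i-1}m)$ and $J_i=(\frac im,\frac{i+k}m)\cap[0,1]$. Consider the statements:

(A′) If $\mathcal Z$ meets $J_i$, then $w_i\le(-d+\delta)/m$.

(B′) If $h-w$ increases by more than $3/m$ across $J_i$, then $w_i\ge(-d-\delta)/m$.

The failure of either statement is an open condition. For large $L$, failure for $(h_\eta,w_\omega,\mathcal Z_\eta)$ implies the corresponding event of Lemma 5 with parameters $\delta/2$, $a=\lfloor(i-1)L/m\rfloor$, $n=\lfloor L/m\rfloor$ and $r=(k+2)n$. The windows overlap at most $C_k$ times. By the portmanteau theorem, the limit violates one of the statements, for some $i$, with probability at most $C_{\delta,k}B/m$.

By Borel–Cantelli, almost surely, for all $\delta$ and $k$, both statements hold for all $i$ whenever $m$ is a large enough power of two. We work on this event.

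Let $\beta\in\mathcal Z\setminus\{0\}$. The hypothesis of (A′) holds for every grid interval contained in $[\beta-\frac k{2m},\beta)$. For $s\in[\frac k{4m},\frac k{2m}]$, those contained in $[\beta-s,\beta)$ cover it up to length $2/m$. Hence
$$\frac{w(\beta)-w(\beta-s)}s\le-d+\delta+\frac{16}k .$$
Every small $s$ lies in such a range. Letting $\delta\to0$ and $k\to\infty$ gives
$$\limsup_{s\downarrow0}\frac{w(\beta)-w(\beta-s)}s\le-d\qquad\text{for all }\beta\in\mathcal Z\setminus\{0\}.\tag{9}$$

The reflection $x\mapsto L-x$ preserves $\mu$ and $\mathcal E$, so the argument also applies to the reflected functions $g$. We conclude that almost surely every hole $(\alpha,\beta)$ satisfies
$$\liminf_{s\downarrow0}\frac{h(\beta-s)}s\ge d,\qquad\liminf_{s\downarrow0}\frac{h(\alpha+s)}s\ge d.\tag{10}$$
In particular, a hole exists if and only if $h\ne0$.

### Step 3: conclusion

(a) Suppose $\{h>0\}=(\alpha,\beta)$. This interval lies in a hole. By (10), $h$ is positive just inside both ends of every hole. So $(\alpha,\beta)$ is itself a hole, and it is the only one. The regularity and the two slope inequalities follow from (8) and (10).

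Suppose $\beta<1$. Since $[\beta,1]\subset\mathcal Z$, (9) gives $(h-w)'\ge d$ almost everywhere on $[\beta,1]$. Take $k>6/d$ and $m$ large. For a grid interval contained in $[\beta-\frac k{2m},\beta)$, the set $J_i$ contains $(\beta,\beta+\frac k{2m})$. So the hypothesis of (B′) holds. Summing as in Step 2 gives $h'(\beta-)\ge-d$, and hence equality. The case $\alpha>0$ follows by reflection.

(b) Having a hole of length at least $\epsilon$ is a closed condition. By Lemma 6 with $M=\epsilon L$,
$$\limsup\nu(G^c)\le CB\epsilon+\Lambda(h\ne0).$$
Let $\epsilon\to0$.

(c) Suppose $h\neq0$, and take a hole $(\alpha,\beta)$. By (10), a component of $\{h>0\}$ begins at $\alpha$ with slope at least $d$. By Rolle's theorem, it contains an interval on which $0<h'<d$ and across which $h'$ goes from $d$ to $0$.

Likewise, the component ending at $\beta$ contains an interval on which $-d<h'<0$ and across which $h'$ goes from $0$ to $-d$. These two intervals are disjoint, and $(\arcsin h')'=F$ on both. By (8),
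$$2\theta\le\int_{\{h>0\}}|F|\le\sqrt{8\,\mathcal I(h)} .$$
Thus $\mathcal I(h)\ge\theta^2/2$, and (6) gives (c). ∎

## 4. Proof of Theorem 1

### Upper bound

Fix $\theta'\in(\theta,\pi/2)$. Put $m(x)=\sin(\theta'(1-2x))$ and $h_*(x)=\int_0^xm$. Under $\mathbf Q$, let the steps $s_1,\dots,s_L$ be independent with means $m_x=m((x-\frac12)/L)$. For a small $\epsilon>0$ chosen below, set
$$V=\{\eta\in\Omega_L:\|h_\eta-h_*\|_\infty\le\epsilon\},\qquad g(\eta)=\mathbf 1_V(\eta)\sqrt{\mathbf Q(\eta)} .$$
The probability measure $\nu$ proportional to $g^2\mu$ is proportional to $\mathbf 1_V\lambda^N\mathbf Q$. We need two estimates.

*First, $\mathbf Q(V)\ge e^{-o(L)}$.* Let $E$ be the event that the first half of the walk is nonnegative and, after rescaling, within $\epsilon$ of $h_*$. Requiring the first $\lceil L^{2/3}\rceil$ steps to go up and applying Kolmogorov's inequality gives $\mathbf Q(E)\ge e^{-CL^{2/3}}$. The sequence $(-s_L,\dots,-s_{L/2+1})$ is an independent copy of the first half. Therefore
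$$\mathbf Q(V)=\sum_j\mathbf Q(E,\eta_{L/2}=j)^2\ge\mathbf Q(E)^2/L .$$

*Second, $\mathbf Q[\mathbf 1_V\lambda^{\gamma N}]\le C$ for some $\gamma>1$.* For small $a>0$, the up-probabilities of the first $aL$ steps lie between $q_-=(1+m(a))/2$ and $q_+=(1+m(0))/2$. As $a\to0$,
$$\varrho:=q_+\frac{1-q_-}{q_-}\longrightarrow\frac{1-\sin\theta'}2<\frac1\lambda .$$
Fix $a$ and $\gamma>1$ with $\lambda^\gamma\varrho<1$, and take $\epsilon<h_*(a)$. On $V$, all zeros are then within $aL$ of an endpoint.

From a zero, the probability of stepping up and returning to zero by time $aL$ is at most $\varrho$. So the number $N_1$ of such successive returns satisfies $\mathbf Q(N_1\ge j)\le\varrho^j$. The reversed walk gives an independent copy $N_2$, and $N=N_1+N_2$ on $V$. This proves the second estimate.

By Hölder's inequality, $\nu(D)\le e^{o(L)}\mathbf Q(D)^{1-1/\gamma}$ for every event $D$. Hence events that are exponentially unlikely under $\mathbf Q$ remain so under $\nu$. In particular $h_\eta\to h_*$ under $\nu$, and flips leaving $V$ contribute $O(e^{-cL})$ to $\mathcal E(g)/\mu(g^2)$.

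Let $b=\operatorname{artanh}m$ and $b_x=\operatorname{artanh}m_x$. A flip at $x$ within $V$ multiplies $g$ by $e^{\pm(b_x-b_{x+1})}$. Also $R_x=\frac14(1-s_xs_{x+1})$ unless $\eta_x\le2$, and the $\nu$-expected number of such sites is $o(L)$. Weighted averages of $s_xs_{x+1}$ concentrate exponentially under $\mathbf Q$, hence under $\nu$. Consequently
$$\frac{L\,\mathcal E(g)}{\mu(g^2)}=\frac L2\sum_x(b_x-b_{x+1})^2\nu(R_x)+o(1)\longrightarrow\frac18\int_0^1b'^2(1-m^2)=\frac{\theta'^2}2 .$$

Finally $V\subset G^c$, so $\mu(g)^2\le\mu(V)\mu(g^2)=o(\mu(g^2))$. The variational principle, followed by $\theta'\downarrow\theta$, gives $\limsup L\,\mathrm{gap}_L\le\theta^2/2$.

### Lower bound

Let $g$ be an eigenfunction with $\mu(g)=0$, $\mu(g^2)=1$ and $\mathcal E(g)=\mathrm{gap}_L=O(1/L)$. Then
$$|\mu(g\mathbf 1_G)|=|\mu(g\mathbf 1_{G^c})|\le\mu(G^c)^{1/2}\to0 .$$
Lemma 7 now gives $\mu(g^2\mathbf 1_G)\to0$. By Proposition 8(b), every subsequential limit law satisfies $\Lambda(h\ne0)=1$. Part (c) gives $\liminf L\,\mathrm{gap}_L\ge\theta^2/2$. ∎

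## 5. Proofs of Theorems 3 and 2(a)

### Uniqueness

For a nonzero droplet $h$, let $\rho_h$ equal $h'$ on $(\alpha,\beta)$, and extend it continuously by constants to $[0,1]$. For $h=0$ put $\rho_h=0$. In both cases $\rho_h\in H^1(0,1)$.

If $u$ is a solution, then $\partial_tu=0$ almost everywhere on $\{u=0\}$. Hence
$$\partial_tu=\tfrac12\partial_x\rho_{u(t)}\quad\text{almost everywhere.}\tag{11}$$

Let $u,v$ be two solutions on a common time interval. Fix a time at which both are droplets, and let $(a,b)$ be a component of $\{v>u\}$. Then $u(a)=v(a)$, and $\rho_v(a)$ is the right derivative of $v$ at $a$. We claim that $\rho_v(a)\ge\rho_u(a)$.

If $u$ is positive just to the right of $a$, this is a comparison of right derivatives. Otherwise $u(a)=v(a)=0$, so $\rho_v(a)\ge d$. In that case $\rho_u(a)$ equals $d$ if $a$ is strictly to the left of the droplet $u$, and is nonpositive otherwise. This proves the claim.

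Symmetrically, $\rho_v(b)\le\rho_u(b)$. Summing over components, (11) gives, for almost every $t$,
$$\partial_t\int(v-u)_+=\frac12\int_{\{v>u\}}\partial_x(\rho_v-\rho_u)\le0 .$$
Uniqueness follows.

### Convergence and existence

Write $u^L(t)=h_{\eta(L^2t)}$. We show that $(u^L)$ is tight and that every limit is almost surely a solution.

**Tightness and condition 1.** For bounded $\phi$, put
$$X_L(\phi)=L^{-2}\sum_{0<x<L}\int_0^T\phi(t,\tfrac xL)\,d\eta_x(L^2t),\qquad\|\phi\|_L^2=\frac1L\sum_{0<x<L}\int_0^T\phi(t,\tfrac xL)^2\,dt .$$
Let $z_x=2\phi(t,x/L)/L$, and let $e_x=\pm1$ be the direction of the available flip at $x$. For the stationary process, both variables
$$\exp\Big(LX_L(\phi)-L^2\int_0^T\sum_xR_x\,(e^{\pm e_xz_x}-1)\,dt\Big)$$
have mean one. With the plus sign, this is the usual exponential martingale. With the minus sign, it is the exponential martingale of the time-reversed process with test function $-\phi$.

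The geometric mean of these two variables has expectation at most one. Since $R_x\le1$ and $\cosh z-1\le z^2$ for $|z|\le1$, we get $\mathbb E_\mu e^{LX_L(\phi)}\le e^{4L\|\phi\|_L^2}$. Using $\min\mu\ge e^{-C_0L}$, from any initial state,
$$\mathbb P\big(X_L(\phi)\ge C_0+1+4\|\phi\|_L^2\big)\le e^{-L}.\tag{12}$$

Take $\phi=\pm\delta^{-1/2}\psi(x)\mathbf 1_{(s,t]}$, with $\psi$ smooth, $|\psi|\le1$ and $0<t-s\le\delta$. A union bound shows that, with probability tending to one,
$$\Big|\int\psi\,(u^L(t)-u^L(s))\Big|\le(C_0+5)\sqrt\delta+o(1)$$
for all such $s,t\in L^{-2}\mathbb Z\cap[0,T]$. With probability tending to one, at most $3L$ flips occur between any two consecutive grid times. The bound therefore extends to all $s,t$. Countably many such functionals generate the topology of the compact space $\mathcal K$. So $(u^L)$ is tight, and its limits are continuous.

Let $u$ be a subsequential limit on $[0,\infty)$. For $\phi\in C_c^\infty((0,T)\times(0,1))$ we have $X_L(\phi)=-\iint u^L\partial_t\phi+o(1)$. By (12) and separability, almost surely
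$$-\iint u\,\partial_t\phi\le C_0+1+4\|\phi\|_2^2\quad\text{for all such }\phi .$$
Thus $\partial_tu\in L^2$.

**Condition 2.** The martingale part of $X_L(\phi)$ has variance $O(1/L)$. When $u^L$ is bounded below by a positive constant on $\operatorname{supp}\phi$, the compensator is $\frac12\iint u^L\partial_x^2\phi+o(1)$. Hence, almost surely, $u$ solves the heat equation weakly on $\{u>0,\ t>0\}$, and therefore classically.

**The positivity set remains an interval.** Suppose $u(t,x)>0$. Run a Brownian motion $W$ from $x$, and stop $u(t-s,W_s)$ when it vanishes. This is a bounded martingale on $[0,t]$, so with positive probability it never vanishes. Hence $(t,x)$ is joined to time zero by the graph of a continuous function along which $u>0$.

Given two such points at time $t$, take the pointwise minimum and maximum of the two functions. Let $D$ be the compact region between their graphs. Since $\{u_0>0\}$ is an interval, $u\ge\epsilon>0$ on the sides and bottom of $D$.

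If $u$ took the value $\epsilon/2$ in $D$, it would solve the heat equation in $D$ up to the first such time. This contradicts the minimum principle. So $u>0$ on $D$, and $\{u(t)>0\}$ is an interval, possibly empty.

**Condition 3.** Let $\bar f$ be the average of $f_t$ over $[0,TL^2]$. By (2) and the convexity of $f\mapsto\mathcal E(\sqrt f)$, we have $L\,\mathcal E(\bar f^{1/2})\le C_0/T$. The corresponding limit law $\Lambda$ is that of $u(\tau)$, where $\tau$ is independent and uniform on $[0,T]$. By Proposition 8(a), $u(t)$ is a droplet for almost every $t$.

Together with uniqueness, this proves Theorem 3. ∎

### The extinction time

Let $u_0(x)=\min(x,1-x)$. Let $v$ solve $\partial_tv=\frac12\partial_x^2v$ on $(0,1)$, with zero boundary values and $v(0)=u_0$. Its Fourier series gives $\int v(t)=A(t)$.

The function $v$ is symmetric and concave in $x$. Its boundary slope $\partial_xv(t,0)=-A'(t)$ decreases continuously from $1$ to $0$. Let $t_1$ be the time at which this slope equals $d$. Then $t_1$ minimizes $t+A(t)/d$.

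On $[0,t_1]$ the function $v$ is a solution of the free boundary problem, so $u=v$ there. At all times $u\le v$, by the maximum principle on $\{u>v\}\subset\{u>0\}$. So after $t_1$, a contact slope of $u$ at $0$ or $1$ has absolute value at most $d$.

Thus, for almost every $t>t_1$ with $u(t)\neq0$, the two contact slopes are exactly $\pm d$. By (11), the area $\int u(t)$ decreases at rate $d$ until it vanishes, and then stays zero. We conclude that
$$u(t)=0\iff t\ge t_1+A(t_1)/d=T_* .$$

### Proof of Theorem 2(a)

If $t<T_*$, Theorem 3 shows that the chain started from $\wedge$ is outside $G$ at time $tL^2$, with probability tending to one. Since $\mu(G)\to1$, its distance to equilibrium tends to one.

For the upper bound, take any sequence of initial states and any $\delta>0$. By (2), there is a deterministic time $t_L\in[T_*L^2,(T_*+\delta)L^2]$ at which $g=\sqrt{f_{t_L}}$ satisfies $L\mathcal E(g)\le C_0/\delta$. By monotonicity and Theorem 3, $h_{\eta(t_L)}\to0$ in probability.

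Proposition 8(b) gives $\mu(g^2\mathbf 1_{G^c})\to0$. Lemma 7 then shows that $g$ is within $o(1)$ of a nonnegative constant in $L^2(\mu)$. Since $\mu(g^2)=1$, this constant tends to one. Hence
$$\|f_{t_L}-1\|_{L^1(\mu)}\le2\|g-1\|_{L^2(\mu)}\to0 .$$
The distance to equilibrium is nonincreasing in time, so it also tends to zero at time $(T_*+\delta)L^2$. ∎

## 6. Proof of Theorem 2(b)

Now let $0<\lambda\le2$. Put $t_0=\pi^{-2}L^2\log L$ and $M=\lceil\sqrt L\log L\rceil$.

### The free dynamics

The *free dynamics* has fixed endpoints, no wall, and flip rates $1/2$. Run it on an interval of length at most $L$ from a deterministic state. Its mean solves the discrete heat equation. With probability $1-O(L^{-10})$,
$$|\zeta_x(t)-\mathbb E\zeta_x(t)|\le M\qquad\text{for all }x\text{ and all }t\le L^3.\tag{13}$$

To see this, let $p_s$ be the Dirichlet heat kernel of $\Delta$. The Doob martingale of $\zeta_x(t)$ has jumps at most $2$, and its bracket is at most $2\int_0^\infty\sum_yp_s(x,y)^2ds\le L$. Freedman's inequality bounds the probability of a deviation of size $M/2$ by $e^{-c\log^2L}$. Take a union bound over sites and integer times. Between integer times, use the Poisson tail for the number of updates at a site.

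Start $\zeta$ from $\wedge+2M$. Its mean lies in $[2M,\,2M+Le^{-\kappa_Lt}]$. On the event (13) it stays far from the wall, so it dominates the polymer. Therefore, from every initial state,
$$\mathbb P(\|\eta(t)\|_\infty>4M)=O(L^{-10})\qquad\text{for }t\in[t_0,L^3].\tag{14}$$

### Lower bound

For $\lambda<2$, [Y, Proposition 3.1] gives $T_{\rm mix}(\varepsilon)\ge t_0-C_\varepsilon L^2$. So let $\lambda=2$. Counting the signs of excursions shows that the equilibrium polymer with endpoint heights $0$ and $b$ is the absolute value of a uniform unconstrained path with those endpoints.

Fix a small $\delta>0$, and choose $b\sim L^{1/2+\delta}$ with the parity of $L/2$. Start from $\wedge$, and let $\tau$ be the first time that $\eta_{L/2}<b$. Until $\tau$, each half of $\eta$ dominates a stationary polymer with endpoint heights $0$ and $b$. By Hoeffding's inequality for sampling without replacement, and stationarity, these two polymers stay above $2b\min(x,L-x)/L-M$ until time $L^3$, with probability tending to one.

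On that event, until $\min(\tau,L^3)$, the polymer is far from the wall on $J=[a,L-a]$, where $a=2\lceil\delta L\rceil$. Up to and including that time, it therefore dominates the free dynamics on $J$ started from $\wedge-a$.

For $t\le(1-13\delta)t_0$, the mean midpoint height of this free dynamics is at least
$$cLe^{-\kappa_{L-2a}t}\ge cL^{1/2+2\delta}>b+M .$$
By (13), $\tau>(1-13\delta)t_0$ with probability tending to one. Since $\mu(\eta_{L/2}\ge b)\to0$, the lower bound follows.

### An entropy inequality for uniform paths

Let $\mathcal U$ be uniform on the $n$-step paths from height $a$ to height $b$. We consider either all such paths (the *free* case) or those with all heights at least $1$ (the *positive* case). Let $\mathcal D=\sum_z\mathcal D_z$ be the Dirichlet form for allowed flips at rate $1/2$. Put $\gamma(a)=0$ in the free case and $\gamma(a)=1/a$ in the positive case. We write $H(\cdot\mid\cdot)$ for relative entropy.

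**Lemma 9.** For every probability measure $\nu=g^2\mathcal U$:

(i) $H(\nu\mid\mathcal U)\le Cn^3\mathcal D(g)$;

(ii) $|\nu(s_1)-\mathcal U(s_1)|^2\le Cn\,\mathcal D(g)$;

(iii) $|\mathcal U(s_1)-\gamma(a)|\le(|a|+|b|)/n$.

*Proof.* The drift of $\eta_x$ is $\Delta\eta_x$, plus, in the positive case, the decreasing function $\mathbf 1\{\eta_{x-1}=\eta_{x+1}=1\}$. So the difference $D_t\ge0$ of the mean heights of two ordered copies satisfies $\partial_tD\le\Delta D$.

Testing against $\sin(\pi x/n)$, as in [W], shows that the gap is at least $\kappa_n$. For any finite reversible chain, [DS, Corollary A.4] implies
$$H(\nu\mid\mathcal U)\le\mathrm{gap}^{-1}(2-\log\min\mathcal U)\,\mathcal D(g).$$
This gives (i).

For (ii), let $P_t$ be the semigroup and put $\Phi=\int_0^\infty(P_ts_1-\mathcal U(s_1))\,dt$. The differential inequality gives $|\Phi(\eta^z)-\Phi(\eta)|\le2\int_0^\infty p_t(1,z)\,dt\le4$. Therefore
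$$|\nu(s_1)-\mathcal U(s_1)|=|\mathcal D(\Phi,g^2)|\le C\sum_z\sqrt{\mathcal D_z(g)}\le C\sqrt{n\,\mathcal D(g)} .$$

For (iii), the free case has $\mathcal U(s_1)=(b-a)/n$. Let $B_n(j)$ count the $n$-step walks with displacement $j$. In the positive case, the reflection principle and the identity $B_{n-1}(j-1)-B_{n-1}(j+1)=\frac jnB_n(j)$ give
$$\mathcal U(s_1)=-\frac an+\frac bn\cdot\frac{1+\varrho}{1-\varrho},\qquad\varrho=\frac{B_n(b+a)}{B_n(b-a)} .$$

Put $z=ab/(n+1)$. If $a+b\le n$, then $\varrho=\prod_i\frac{1-z_i}{1+z_i}$, where $(n+1)z_i$ runs over $|b-a|+1,|b-a|+3,\dots,b+a-1$. Here $\sum z_i=z$. Otherwise $\varrho=0$ and, by parity, $z\ge1$. In both cases $1-2z\le\varrho\le1/(1+2z)$. Hence $\big|\frac{1+\varrho}{1-\varrho}-\frac1z\big|\le1$, which gives (iii). ∎

**Lemma 10.** Take $a=b=0$ in the free case, or $a=b=1$ in the positive case. Let $n\le L$, let $k=\lceil L^{0.6}\rceil$, and let $r\in[L^{0.9},L]$ be an integer. Then
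$$H(\nu\mid\mathcal U)\le Cr^2\mathcal D(g)+C\,\mathbf 1_{\{r<L\}}\frac n{r^2}\,\nu(\|\eta\|_\infty^2)+n^2\,\nu(\|\eta\|_\infty>k/8).$$

*Proof.* Reveal the steps in order, with filtration $(\mathcal F_x)$, and use the chain rule for entropy. By Lemma 9(i), the last $\min(k,n)$ steps together contribute at most $Ck^3\mathcal D(g)\le Cr^2\mathcal D(g)$.

For $x\le n-k$, put $m=\mathcal U(s_x\mid\mathcal F_{x-1})$ and $m'=\nu(s_x\mid\mathcal F_{x-1})$. The conditional relative entropy of step $x$ is always at most $n$. Using this bound when $|\eta_{x-1}|>k/8$ gives the last term of the lemma. Otherwise, either the step is deterministic or Lemma 9(iii) gives $|m|\le3/4$. In the latter case the conditional relative entropy is at most
$$\frac{(m'-m)^2}{1-m^2}\le3(m'-m)^2 .$$

Let $y=\min(x-1+r,n)$, and let $\mathcal G$ be generated by the heights outside $(x-1,y)$. Applying Lemma 9(ii) conditionally gives
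$$\nu\big[(\nu(s_x\mid\mathcal G)-\mathcal U(s_x\mid\mathcal G))^2\big]\le Cr\sum_{z=x}^{y-1}\mathcal D_z(g).$$
If $y=n$, which always holds when $r=L$, then $\mathcal U(s_x\mid\mathcal G)=m$. Otherwise two applications of Lemma 9(iii) give $|\mathcal U(s_x\mid\mathcal G)-m|\le4\|\eta\|_\infty/r$.

By Jensen's inequality, $\nu[(m'-m)^2]\le\nu[(\nu(s_x\mid\mathcal G)-m)^2]$. Summing over $x$ completes the proof. ∎

### Upper bound

We claim that for every initial state, every $t\in[t_0,L^3]$ and every integer $r\in[L^{0.9},L]$,
$$H(t)\le Cr^2\mathcal E(\sqrt{f_t})+C\,\mathbf 1_{\{r<L\}}\,LM^2/r^2+C.\tag{15}$$

*The case $\lambda=2$.* Write $\eta=|\zeta|$, with $\zeta$ a uniform free bridge, and take $g(\zeta)=\sqrt{f_t(|\zeta|)}$. This preserves the relative entropy. A flip of $\zeta$ either flips $\eta$ at the same site or leaves it unchanged, so $\mathcal D(g)\le C\mathcal E(\sqrt{f_t})$. Lemma 10 and (14) give (15).

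*The case $\lambda<2$.* Given the zero set, $\mu$ is a product of uniform measures on excursions. Removing the first and last steps of an excursion leaves a positive path from $1$ to $1$. Tensorization of entropy, Lemma 10 and (14) bound the average conditional entropy by the right side of (15).

It remains to show that the relative entropy of the zero set is $O(1)$. It is at most the expectation of $-\log\mu(\text{zero set})$. We have $Z_L\asymp2^LL^{-3/2}$ by [CMT, §2.1], and there are at least $c2^nn^{-3/2}$ excursions of even length $n$.

Put $\hat x=\min(x,L-x)$. Set aside one excursion containing $L/2$. Every other excursion has length at most $\hat x$, where $x$ is its endpoint nearer to $L/2$. Consequently
$$-\log\mu(\text{zero set of }\eta)\le C+C\sum_{0<x<L}\mathbf 1_{\{\eta_x=0\}}\log\hat x.\tag{16}$$

For even $x$, choose an even $j\le\hat x$ of order $\hat x^{3/4}$. On $[x-j,x+j]$, the polymer dominates the dynamics with zero boundary heights started from the lowest path. By (1) and submultiplicativity, that dynamics is within $e^{-L^{1/3}}$ of equilibrium at times $t\ge t_0$. Hence
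$$\mathbb P(\eta_x(t)=0)\le\lambda Z_j^2/Z_{2j}+e^{-L^{1/3}}\le C\hat x^{-9/8}.$$
So the right side of (16) has bounded expectation, and (15) follows.

*Conclusion.* Combine (2) and (15) with $r=\lceil L/\log L\rceil$. This gives
$$H'\le-cL^{-2}\log^2L\,\big(H-C\log^4L\big),$$
so $H(t_0+L^2)\le C\log^4L$. Next take $r=L$, which gives $H'\le-cL^{-2}(H-C)$. Thus $H(t')\le C$ at a time $t'=t_0+O(L^2\log\log L)$.

For $R>1$ we have $\mu(f_{t'}\mathbf 1_{\{f_{t'}>R\}})\le(H(t')+1)/\log R$. Apply the gap bound (1) to the remaining part of $f_{t'}$. We obtain
$$\|f_{t'+s}-1\|_{L^1(\mu)}\le\frac C{\log R}+Re^{-\kappa_Ls}.$$
Choosing first $R$ and then $s/L^2$ large gives
$$T_{\rm mix}(\varepsilon)\le\pi^{-2}L^2\log L+O(L^2\log\log L).$$
This completes the proof of Theorem 2. ∎
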